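\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\PSL}{\mathrm{PSL}}

\begin{document}

\title[Hyperfiniteness of locally discrete circle actions]{Hyperfiniteness of locally discrete analytic actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

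\begin{abstract}
We show that the orbit equivalence relation of any locally discrete group of real-analytic circle diffeomorphisms is hyperfinite. The group may be infinitely generated and may have unbounded torsion.
\end{abstract}

\maketitle

\section{Introduction}

A Borel action of a countable group divides a space into orbits, and one may ask how complicated this partition is. The orbit equivalence relation is called \textbf{hyperfinite} if it is the union of an increasing sequence of Borel equivalence relations with finite classes. When a measure is given and a null set may be discarded, hyperfiniteness amounts to amenability, by the theorem of Connes, Feldman and Weiss \cite{CFW}. When no set may be discarded, it is not known whether amenability suffices \cite[\S 6.2]{JKL}, and proofs of hyperfiniteness have to exploit the geometry of the action.

For groups of M\"obius transformations of the circle, the dividing line is discreteness. A discrete subgroup of $\PSL_2(\RR)$ acts amenably \cite[\S 4.3]{Zim}, whereas Carri\`ere and Ghys \cite{CG} showed that a countable dense subgroup does not. Borel hyperfiniteness holds, for instance, for the modular group by Jackson, Kechris and Louveau \cite[\S 1.4]{JKL}, and for cocompact Fuchsian groups by Huang, Sabok and Shinko \cite{HSS}.

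In the group of real-analytic diffeomorphisms of the circle, the role of Fuchsian groups is played by the \textbf{locally discrete} groups: those in which no sequence of nontrivial elements tends to the identity in the $C^1$ topology on some arc. Such groups need not be of Fuchsian type, even when they act minimally \cite{PingPong}. It is natural to ask whether their orbit equivalence relations are nevertheless all amenable, or even hyperfinite.

For finitely generated groups, the expected route to an answer is the programme of Deroin, Filimonov, Kleptsyn and Navas \cite{DFKN}, which predicts that the action is described by a Markov partition. This programme has been carried out for expanding actions \cite{Der}, for free groups \cite{DKN}, for groups with infinitely many ends \cite{Ends}, and for finitely presented one-ended groups with bounded torsion \cite{FK}. These works leave open the remaining one-ended groups, and they do not apply to infinitely generated ones. We are not aware of a published result giving amenability for all locally discrete groups, even with respect to Lebesgue measure, nor have we seen the Borel form of the question stated in print.

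We answer the question in its Borel form, with no hypothesis on the algebraic structure of the group.

\begin{thmintro}\label{thm:A}
Let $G$ be a locally discrete group of real-analytic diffeomorphisms of the circle. Then the orbit equivalence relation of $G$ on the circle is hyperfinite.
\end{thmintro}

In particular, this relation is amenable with respect to every quasi-invariant measure. The result of Carri\`ere and Ghys shows that local discreteness cannot be omitted. Our proof bypasses the programme of \cite{DFKN} and does not complete it: we neither expand small arcs nor construct a Markov partition.

Instead, we measure the distance from a point $x$ to a point $gx$ of its orbit by the inverse of the radius of univalence of $g$ at $x$, and we give $gx$ the weight $g'(x)^2$. This makes each free orbit a quasi-metric measure space, well defined up to rescaling. A Margulis-type lemma (Proposition~\ref{prop:margulis}) and an analysis of torsion (Theorem~\ref{thm:thick}) show that this space has at most quadratic growth along some sequence of radii. We have no control over the sequence, which depends on the point. In \S\ref{sec:endgame} we prove that such a bound is already enough for hyperfiniteness (Theorem~\ref{thm:criterion}). The same criterion yields the following statement about graphs.

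\begin{thmintro}\label{thm:B}
Let $\Gamma$ be a locally finite Borel graph such that
\[
\liminf_{R\to\infty}\frac{\log|B_\Gamma(x,R)|}{\log R}<\infty
\]
for every vertex $x$. Then the connectedness relation of $\Gamma$ is hyperfinite.
\end{thmintro}

For graphs of uniformly polynomial growth this is a theorem of Bernshteyn and Yu \cite{BY}. Greb\'ik, Marks, Rozho\v{n} and Shinko \cite{GMRS} allow pointwise growth $\exp(O(R^\gamma))$ with $\gamma\approx0.15$, but they need the bound at all large radii. Theorem~\ref{thm:B} imposes nothing outside a sequence of radii, which may be arbitrarily sparse.

Several ingredients come from earlier work. Iterated commutators are used as in Ghys \cite{Ghy}, and Proposition~\ref{prop:margulis} is a variant of his theorem on pseudo-solvable groups. Nets at doubling scales, followed by a finite index argument, appear in the proof of Jackson, Kechris and Louveau for groups of polynomial growth \cite{JKL}. Doubling scales that depend on the point were used by Papasoglu \cite{Pap}, and tail equivalence relations of finite index by Naryshkin and Vaccaro \cite{NV}.

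\section{Preliminaries}

\subsection{Circle diffeomorphisms}\label{sub:circle}
We write $\TT=\RR/\ZZ$. Until the end of \S\ref{sec:thick}, $G$ is a locally discrete group of orientation-preserving real-analytic diffeomorphisms of $\TT$. The restrictions of its elements to an arc form a discrete subset of a separable space, so $G$ is countable. We put $[u,v]=uvu^{-1}v^{-1}$.

We use the following classical facts. A nontrivial element of $G$ has finitely many fixed points, and it has none if it is of finite order. Finite subgroups of $G$ are cyclic. Lifts to $\RR$ of commuting elements commute, because the translation number is a conjugacy invariant. Finally, by Herman \cite[Ch.~VII]{Her}, if a $C^2$ diffeomorphism $f$ has irrational rotation number, with convergents $p_n/q_n$, then $f^{q_n}\to\id$ in the $C^1$ topology. Hence all elements of $G$ have rational rotation number.

\subsection{Univalent functions}\label{sub:koebe}
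Let $D(x,s)\subseteq\CC$ be the open disc of centre $x$ and radius $s$. If $\phi$ is univalent on $D(x,s)$, the theorems of Koebe \cite[Ch.~2]{Dur} give
\begin{equation}\label{eq:quarter}
\phi(D(x,s))\supseteq D\big(\phi(x),|\phi'(x)|s/4\big)
\end{equation}
and
\begin{equation}\label{eq:growth}
\tfrac49\,|\phi'(x)|\,|z-x|\le|\phi(z)-\phi(x)|\le4\,|\phi'(x)|\,|z-x|\qquad\text{if }|z-x|\le s/2 .
\end{equation}
Moreover, the univalent functions $\phi$ on $D(0,1)$ with $\phi(0)\in[0,1]$ and $\phi'(0)\in[1,2]$ form a compact set $\mathcal K$ for locally uniform convergence.

\subsection{Descriptive set theory}
A \textbf{countable Borel equivalence relation} on a standard Borel space $Z$ is a Borel subset $E$ of $Z\times Z$ which is an equivalence relation with countable classes. We write $[x]$ for the class of $x$. By the Lusin--Novikov theorem \cite[Theorem~18.10]{Kec}, a Borel set with countable sections is a countable union of graphs of partial Borel functions. Thus quantifying over $[x]$, summing over $[x]$, and choosing an element of a nonempty Borel section in $[x]$ are Borel operations. We shall also need three standard results.

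\begin{lemma}\label{lem:dst}
\begin{enumerate}
\item \cite[Corollary~8.2]{DJK} If $f$ is a countable-to-one Borel self-map of a standard Borel space, then its \textbf{tail equivalence relation}, defined by $\exists m,n\ f^m(v)=f^n(v')$, is hyperfinite.
\item \cite[Proposition~1.3]{JKL} If $F\subseteq E$ are countable Borel equivalence relations, $F$ is hyperfinite, and each $E$-class contains finitely many $F$-classes, then $E$ is hyperfinite.
\item \cite[\S4]{KST} A locally finite Borel graph has a Borel proper colouring with countably many colours. A locally countable Borel graph with such a colouring has a Borel maximal independent set.
\end{enumerate}
\end{lemma}

\section{Basic definitions and first estimates}

We use the same letter for a point of $\TT$ and for a chosen lift in $\RR$. Likewise, we use the same letter for an element of $G$, a lift of it, and the holomorphic extension of this lift to a disc with real centre. Identities between such extensions follow from the corresponding identities on the real axis.

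\begin{definition}
For $x\in\TT$, $0<s\le1/2$ and $0<\eta\le 1/8$, let $T(x,s,\eta)$ be the set of $g\in G$ having a lift that extends holomorphically to $D(x,s)$ and satisfies $|g(z)-z|\le\eta s$ there. For $g\in T(x,s,\eta)$ we always work with this lift.
\end{definition}

\begin{lemma}\label{lem:basic}
Let $x\in\TT$ and $0<s\le1/2$.
\begin{enumerate}
\item If $g\in T(x,s,\eta)$ and $\eta\le1/32$, then $g^{-1}\in T(x,s/2,2\eta)$ and $g^2\in T(x,s/2,4\eta)$.
\item There is $\eta>0$ with $T(x,s,\eta)=\{1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $w\in D(x,s/2)$, Cauchy's estimate shows that $z\mapsto w-(g(z)-z)$ is a contraction of the closure of $D(x,3s/4)$ into itself. Its fixed point depends holomorphically on $w$, lies within $\eta s$ of $w$, and extends $g^{-1}$. The assertion about $g^2$ is immediate.

(2) Otherwise some sequence of nontrivial elements tends to the identity uniformly on $D(x,s)$, and hence in $C^1$ on $[x-s/2,x+s/2]$.
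\end{proof}

The next estimate is the one used in \cite{Ghy}.

\begin{lemma}\label{lem:comm}
Let $u,v\in G$ and $0<\tau<s$. Suppose that $u^{\pm1}$ and $v^{\pm1}$ are holomorphic on $D(x,s)$, where $|u^{\pm1}-\id|\le a$ and $|v^{\pm1}-\id|\le b$, with $a,b\le\tau/8$. Then $[u,v]^{\pm1}$ are holomorphic on $D(x,s-\tau)$, where they differ from the identity by at most $4ab/\tau$.
\end{lemma}
\begin{proof}
For $z\in D(x,s-\tau)$ put $\zeta=u^{-1}v^{-1}(z)$, and write $U=u-\id$, $W=v-\id$. Then
\[
[u,v](z)-z=uv(\zeta)-vu(\zeta)=\big(U(v\zeta)-U(\zeta)\big)-\big(W(u\zeta)-W(\zeta)\big).
\]
The points $\zeta,u\zeta,v\zeta$ lie in $D(x,s-\tau/2)$, where $|U'|\le2a/\tau$ and $|W'|\le2b/\tau$. The bound follows, and $[u,v]^{-1}=[v,u]$.
\end{proof}

\begin{definition}
A point $x\in\TT$ is \textbf{thick} if there is $\eta>0$ such that $T(x,s,\eta)=\{1\}$ for arbitrarily small values of $s$.
\end{definition}

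\begin{example}
Suppose that $G$ contains an element $g\ne1$ with $g(x)=x$ and $g'(x)=1$. Then $g-\id=O(s^2)$ on $D(x,s)$, so $x$ is not thick. For a Fuchsian group, this is the case of a geodesic ray that runs straight into a cusp. A ray may also make longer and longer excursions into the thin part of the quotient surface. This is why the definition asks only for a sequence of scales.
\end{example}

\section{Elementary subgroups}

The first lemma goes back to Hector and Nakai (see \cite{Nak,Ends}). We include the argument because $G$ is not assumed to be finitely generated.

\begin{lemma}\label{lem:stab}
The stabiliser in $G$ of a point of $\TT$ is trivial or infinite cyclic.
\end{lemma}
\begin{proof}
Let $H\ne\{1\}$ be the stabiliser of $p$, and let $z$ be a coordinate centred at $p$. Choose $f\in H\setminus\{1\}$ for which $f(z)-z$ vanishes at $0$ to the lowest order, say $k+1$. Passing to $f^{-1}$ if needed, assume that $f(z)<z$ for small $z>0$. The theorems of Koenigs (for $k=0$) and Leau--Fatou (for $k\ge1$) \cite[\S8 and \S10]{Mil} give an analytic diffeomorphism $w$ from an interval $(0,t)$ onto a half-line $(w_0,\infty)$, such that $w\circ f=w+1$ and $w'(z)\sim\alpha z^{-k-1}$ as $z\to0$, for some $\alpha\neq0$.

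Every $g\in H$ satisfies $g(z)=z+bz^{k+1}+O(z^{k+2})$ for some $b\in\RR$. Therefore $\hat g=wgw^{-1}$ satisfies $\hat g(u)-u\to\tau(g)$ and $\hat g'(u)\to1$ as $u\to\infty$, for some $\tau(g)\in\RR$. In the coordinate $w$, the elements $g_n=f^{-n}gf^n$ thus converge to the translation by $\tau(g)$, in $C^1$ on compact subintervals of $(w_0+|\tau(g)|,\infty)$.

It follows that $g_n^{-1}g_{n+1}\to\id$ in $C^1$ on an arc, so $g_n=g_{n+1}$ for large $n$. This means that $g$ commutes with $f$. Hence $g=g_n$ for all $n$, and $g$ is the translation by $\tau(g)$ on $(w_0+|\tau(g)|,\infty)$. So $\tau\colon H\to\RR$ is an injective homomorphism, and its image is discrete because $G$ is locally discrete.
\end{proof}

\begin{remark}
For a group without finite orbits, local discreteness is often required only on arcs that meet the minimal set. The two definitions agree. Indeed, the above proof can be run on a side of $p$ on which the minimal set accumulates, so the weaker condition already makes the stabiliser of each gap cyclic. Elements close to the identity on an arc inside a gap stabilise that gap, and the nonzero powers of one analytic diffeomorphism with fixed points cannot tend to the identity on an arc.
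\end{remark}

\begin{definition}
Let $a\in G$ have infinite order. By \S\ref{sub:circle}, the set $P(a)$ of its periodic points is finite and nonempty. Put $M(a)=\{g\in G\mid gP(a)=P(a)\}$. A subgroup of $G$ is \textbf{elementary} if it is finite or is contained in some $M(a)$.
\end{definition}

\begin{lemma}\label{lem:M}
Let $a\in G$ have infinite order, and let $M=M(a)$.
\begin{enumerate}
\item $M$ is virtually cyclic, and $M(u)=M$ for every $u\in M$ of infinite order.
\item If $g\in G$ conjugates an element of $M$ of infinite order into $M$, then $g\in M$.
\item Any two squares in $M$ commute, and a commutator of elements of $M$ is trivial or of infinite order.
\item If $x\notin P(a)$, then $x$ is not a limit of points $gx$ with $g\in M\setminus\{1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M_0$ be the pointwise stabiliser of $P(a)$. It is infinite cyclic by Lemma~\ref{lem:stab}, and its generator has $P(a)$ as its set of fixed points. Since $M$ preserves the cyclic order of $P(a)$, the quotient $M/M_0$ is finite and cyclic.

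An element $u\in M$ of infinite order has a nontrivial power in $M_0$, so $P(u)=P(a)$. This gives (1). It also gives (2), because $gP(u)=P(gug^{-1})$. The centraliser of $M_0$ in $M$ has index at most $2$, and it is abelian, being a central extension of a cyclic group. As commutators lie in $M_0$, (3) follows. Finally, if $g\in M$ and $gx$ lies in the component of $\TT\setminus P(a)$ containing $x$, then $g\in M_0$. The generator of $M_0$ has no fixed point in this component, whence (4).
\end{proof}

By (1), an infinite elementary group $H$ contains elements of infinite order, and $H\le M(a)$ for each such element $a\in H$. We set $\eps_0=10^{-3}$.

\begin{prop}\label{prop:margulis}
Every finite subset $S$ of $T(x,s,\eps_0)$ generates an elementary group.
\end{prop}
\begin{proof}
Put $S_{-1}=S_0=S\cup S^{-1}$, and for $j\ge0$ put
\[
S_{j+1}=\{[u,v]^{\pm1}\mid u\in S_j,\ v\in S_j\cup S_{j-1}\}.
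\]
Rescale so that $D(x,s/2)$ becomes the unit disc, and let $\alpha=2\eps_0<2^{-8}$. We claim that the elements of $S_j$ are holomorphic on the disc of radius $\frac12+2^{-j-1}$, where they are within $\alpha4^{-j}$ of the identity. For $j=0$ this is Lemma~\ref{lem:basic}(1). The inductive step is Lemma~\ref{lem:comm}, with $\tau=2^{-j-2}$, $a=\alpha4^{-j}$ and $b=4a$. By Lemma~\ref{lem:basic}(2), we conclude that $S_j\subseteq\{1\}$ for all large $j$.

Let $H_j=\langle S_j\cup S_{j+1}\rangle$. Then $H_0=\langle S\rangle$, and $H_j$ is trivial for large $j$. It therefore suffices to show that, for $j\ge1$, if $H_j$ is elementary then so is $H_{j-1}$. Write $C=\langle S_j\rangle$. By construction,
\begin{equation}\label{eq:normal}
uCu^{-1}\le H_j\quad\text{and}\quad[u,u']\in C\qquad\text{for all }u,u'\in S_{j-1}.
\end{equation}

Suppose first that $C$ is infinite, and pick $a\in C$ of infinite order. Then $H_j\le M(a)$. By \eqref{eq:normal} and Lemma~\ref{lem:M}(2), also $S_{j-1}\subseteq M(a)$.

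Suppose next that $C$ is finite and that some $u\in S_{j-1}$ does not normalise it. The subgroup $A=\langle C,u^{-1}Cu\rangle$ of $H_j$ has two distinct finite subgroups of the same order. It is therefore not cyclic, and hence it is infinite. Pick $a\in A$ of infinite order, so that $H_j\le M(a)$. Since $uAu^{-1}\le H_j$, we have $u\in M(a)$. The group $M(a)$ is determined by $H_j$, so it contains every element of $S_{j-1}$ that does not normalise $C$. If $u'\in S_{j-1}$ does normalise $C$, then by \eqref{eq:normal} it conjugates $\langle C,u\rangle$ into itself. This subgroup of $M(a)$ contains $a$, so $u'\in M(a)$ too.

In the remaining case, $C$ is a finite normal subgroup of $H_{j-1}$, and the quotient is finitely generated and abelian. If $H_{j-1}$ is infinite, it has an element $a$ of infinite order. Each conjugate of $a$ in $H_{j-1}$ lies in the group $C\langle a\rangle$, and so has a nontrivial power in common with $a$. Hence $H_{j-1}$ preserves $P(a)$.
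\end{proof}

\section{Thick points}\label{sec:thick}

In this section $x$ is a point of $\TT$ with trivial stabiliser. We take $x=0$ and abbreviate $D(x,s)$ and $T(x,s,\eta)$ to $D(s)$ and $T(s,\eta)$. For $g\ne1$ in some $T(s,\eta)$, we set $\delta(g)=|g(0)|>0$. We fix
\[
\Lambda=10^4\qquad\text{and}\qquad\eps=2/\Lambda ,
\]
so that $4\eps\le\eps_0$. Constants implicit in $O(\cdot)$ are absolute, and $\eta_0\in(0,\eps)$ is an absolute constant, small compared with $\Lambda^{-2}$.

Our first lemma allows an element to be carried to a much smaller scale, by reducing it modulo a torsion element.

\begin{lemma}\label{lem:reduce}
Let $v\in T(s,\eta_0)$ be nontrivial and of finite order, and put $s'=\Lambda\delta(v)$. Then $s'\le s/2$ and $v\in T(s',\eps)$. If $g\in T(s,\eps_0)$ commutes with $v$, then $v^mg\in T(s',\eps)$ for some $m\in\ZZ$.
\end{lemma}
\begin{proof}
Write $\delta=\delta(v)\le\eta_0s$. By Lemma~\ref{lem:basic}(1) and Cauchy's estimates, on $D(s/4)$ we have
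\[
u'=1+O(\eta_0),\quad u''/u'=O(\eta_0/s)\quad(u=v^{\pm1}),\qquad|g'-1|\le2\eps_0,\quad g''/g'=O(1/s).
\]
The first two assertions follow at once.

Let $\Delta$ be the closed interval between $0$ and $v(0)$. As $v$ has no real fixed point, there are $u\in\{v,v^{-1}\}$ and $n\ge0$ with $u^ng(0)\in\Delta$. The points $y_i=u^ig(0)$, for $0\le i\le n$, form a monotone sequence in $[-\eps_0s,\eps_0s]$. Put $\delta_i=|u(y_i)-y_i|$. Then $\delta_i\le\eta_0s$ and $\sum_{i<n}\delta_i\le s$. Also $\delta_0=|g(u(0))-g(0)|$ lies between $\delta/2$ and $2\delta$.

Let $U=D(y_0,8\Lambda\delta_0)$. We show by induction on $i\le n$ that $u^i$ is holomorphic on $U$ and that
\begin{equation}\label{eq:dist}
\log\frac{(u^i)'(z)}{(u^i)'(y_0)}=O(\Lambda\eta_0)\qquad(z\in U).
\end{equation}
Suppose that this is known for all $l\le i$, where $i<n$. For such $l$, the quotient in \eqref{eq:dist} has modulus between $1/2$ and $2$. Hence $\delta_l\ge\frac12(u^l)'(y_0)\delta_0$, and
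\[
u^l(U)\subseteq D(y_l,32\Lambda\delta_l)\subseteq D(s/4).
\]
Thus $u^{i+1}$ is holomorphic on $U$. By the chain rule, the left side of \eqref{eq:dist} for $i+1$ has modulus at most $\sum_{l\le i}32\Lambda\delta_l\cdot O(\eta_0/s)=O(\Lambda\eta_0)$, with a constant independent of $i$.

Now let $h=u^ng$. Since $g(D(s'))\subseteq U$, the map $h$ is holomorphic on $D(s')$, where $h'(z)/h'(0)=1+O(\Lambda\eta_0)$. As $h$ commutes with $v$ and $|h(0)|\le\delta$,
\[
h(v(0))-h(0)=v(h(0))-h(0)=v(0)\big(1+O(\eta_0)\big).
\]
Therefore $h'=1+O(\Lambda\eta_0)$ on $D(s')$. It follows that $|h(z)-z|\le\delta+O(\Lambda^2\eta_0)\delta\le2\delta=\eps s'$ on this disc.
\end{proof}

\begin{lemma}\label{lem:torsion}
Assume that $x$ is not thick. Then, for all sufficiently small $s$, the elements of $T(s,\eps)$ have finite order and commute with each other.
\end{lemma}
\begin{proof}
Choose $s_0$ such that $T(s,\eta_0/4)\ne\{1\}$ for all $s\le s_0$. Suppose that $s\le s_0$ and that $g\in T(s,\eps)$ has infinite order, and let $M=M(g)$. Take $h\ne1$ in $T(s,\eta_0/4)$. By Proposition~\ref{prop:margulis}, $h\in M$.

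If $h$ has infinite order, it is an element of infinite order in $M\cap T(s/2,\eps)$. If $h$ has finite order, it moves all real points in the same direction, so $v=h^2$ is a nontrivial element of $T(s/2,\eta_0)$. By Lemma~\ref{lem:M}(3), $v$ commutes with $g^2\in T(s/2,\eps_0)$. Lemma~\ref{lem:reduce} then gives an element $v^mg^2$ of $M\cap T(s',\eps)$ with $s'\le s/2$, and this element has infinite order.

In both cases we can repeat the argument with the new element, and $M$ does not change, by Lemma~\ref{lem:M}(1). We obtain nontrivial elements of $M$ moving $x$ by arbitrarily small amounts. Since $x$ has trivial stabiliser, $x\notin P(g)$, and this contradicts Lemma~\ref{lem:M}(4).

Finally, let $s\le s_0$ and $g,h\in T(s,\eps)$. By Lemmas~\ref{lem:basic}(1) and~\ref{lem:comm}, $[g,h]\in T(s/4,\eps)$, so $[g,h]$ has finite order. The group $\langle g,h\rangle$ is elementary. Hence $[g,h]=1$, either because this group is finite cyclic or by Lemma~\ref{lem:M}(3).
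\end{proof}

\begin{theorem}\label{thm:thick}
Every point with trivial stabiliser is thick.
\end{theorem}
\begin{proof}
Suppose that $x=0$ is not thick. Starting from a sufficiently small $s_1$, we choose recursively nontrivial elements $v_k\in T(s_k,\eta_k)$, with $\eta_k\le\eta_0$ and $\eta_k\to0$, and we set
\[
\delta_k=\delta(v_k),\qquad s_{k+1}=\Lambda\delta_k\le s_k/2 .
\]
Choosing the elements at scale $2s_k$ and inverting them when necessary, we arrange that $v_k(0)>0$. By Lemma~\ref{lem:torsion}, each $v_k$ has finite order. We will show that $v_k\to\id$ in $C^1$ on $[0,\delta_1]$, contradicting local discreteness.

\emph{The elements $v_k$ commute.} We prove by induction that $\langle v_1,\dots,v_{k-1}\rangle$ is generated by a subset $\Sigma$ of $T(s_k,\eps)$. Given $\Sigma$, Lemma~\ref{lem:torsion} shows that $v_k$ commutes with its elements. By Lemma~\ref{lem:reduce}, we may multiply each of them by a power of $v_k$ so that it belongs to $T(s_{k+1},\eps)$. Adding $v_k$ completes the induction.

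In particular, for $j<k$ the element $v_jv_k^{-1}$ has finite order. Since $0<\delta_k<\delta_j<1$, it is nontrivial, and so
\begin{equation}\label{eq:order}
y<v_k(y)<v_j(y)\qquad\text{for all }y\in\RR\text{ and }j<k.
\end{equation}

\emph{Transport to the first scale.} Write $\Delta_j=[0,\delta_j]$. Fix $k\ge3$ and $y_1\in\Delta_1$. For $j=2,\dots,k-1$, choose $y_j\in\Delta_j$ and $m_j\ge0$ with $y_{j-1}=v_j^{m_j}(y_j)$. For $1\le j<k$ put
\[
J_j=[y_j,v_k(y_j)]\qquad\text{and}\qquad\theta_j=|J_j|/\delta_j .
\]
Then $\theta_{k-1}\le\eta_ks_k/\delta_{k-1}=\Lambda\eta_k$.

Let $2\le j<k$. By commutation, $J_{j-1}=v_j^{m_j}(J_j)$, and by \eqref{eq:order}, $J_j$ is contained in $\Delta_j'=[0,v_j^2(0)]$. The intervals $v_j^l(\Delta'_j)$, for $0\le l\le m_j$, lie in $[0,s_j/2]$ and cover almost every point at most twice. On $[0,s_j/2]$ we have $(\log v_j')'=O(\eta_0/s_j)$. So for $l\le m_j$ the oscillation of $\log(v_j^l)'$ on $\Delta_j'$ is $O(\eta_0)$, and hence
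\begin{equation}\label{eq:relative}
|v_j^l(J_j)|\le2\theta_j\,|v_j^l(\Delta_j)|\qquad(0\le l\le m_j).
\end{equation}
Taking $l=m_j$ gives $|J_{j-1}|\le2\theta_j\eta_0s_j=2\Lambda\eta_0\theta_j\delta_{j-1}$, so that $\theta_{j-1}\le\theta_j/2$. Summing \eqref{eq:relative} over $l$ gives $\sum_l|v_j^l(J_j)|\le\theta_js_j$, so the oscillation of $\log(v_j^{m_j})'$ on $J_j$ is at most $\theta_j$. Differentiating $v_kv_j^{m_j}=v_j^{m_j}v_k$ at $y_j$, we deduce that
\[
|\log v_k'(y_{j-1})-\log v_k'(y_j)|\le\theta_j .
\]

Since $y_{k-1}\in D(s_k/2)$, we have $\log v_k'(y_{k-1})=O(\eta_k)$. Adding up, we find
\[
|\log v_k'(y_1)|\le O(\eta_k)+2\Lambda\eta_k\qquad\text{and}\qquad|v_k(y_1)-y_1|=\theta_1\delta_1\le\Lambda\eta_k .
\]
These bounds are uniform in $y_1\in\Delta_1$ and tend to $0$, which is the required contradiction.
\end{proof}

We now turn thickness into a bound on volume.

\begin{definition}
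For $g\in G$ and $x\in\TT$, let $r(g,x)\in(0,\infty]$ be the largest $r$ such that a lift of $g$ extends univalently to $D(x,r)$.
\end{definition}

\begin{prop}\label{prop:volume}
For each $\eta>0$ there is a constant $C_\eta$ with the following property. If $x\in\TT$, $s\le1/2$ and $T(x,s/2,\eta)=\{1\}$, then
\[
\sum_{g\,:\,r(g,x)\ge s}g'(x)^2\le C_\eta\,s^{-2}.
\]
\end{prop}
\begin{proof}
If $r(g,x)\ge s$, then $sg'(x)\le5$ by \eqref{eq:growth}, because $|g(x+s/2)-g(x)|<1$. For $i\ge-2$, let $G_i$ be the set of such $g$ with $2^{-i}<sg'(x)\le2^{1-i}$. It suffices to show that $|G_i|$ is at most a constant, depending on $\eta$, times $2^i$.

Cover $\TT$ by at most $2^{i+2}$ images of intervals $[p,p+2^{-i}]$, and fix one of these intervals. For each $g\in G_i$ having a lift with $g(x)\in[p,p+2^{-i}]$, the function
\[
\phi_g(z)=2^i\big(g(x+sz)-p\big)
\]
belongs to the compact set $\mathcal K$ of \S\ref{sub:koebe}. By Rouch\'e's theorem and compactness, $\mathcal K$ is covered by finitely many sets, depending only on $\eta$, such that for $\phi,\psi$ in the same set the map $\psi^{-1}\circ\phi$ is defined on $D(0,1/2)$ and is within $\eta/2$ of the identity there. If $\phi_g$ and $\phi_h$ lie in the same set, then $h^{-1}g\in T(x,s/2,\eta)$, and so $g=h$.
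\end{proof}

\section{Endgame}\label{sec:endgame}

We prove the hyperfiniteness criterion and then deduce Theorems~\ref{thm:A} and~\ref{thm:B}. Let $E$ be a countable Borel equivalence relation on a standard Borel space $Z$.

\begin{definition}\label{def:gauge}
A \textbf{gauge} on $E$ is a pair of Borel functions $c\colon E\to(0,\infty)$ and $\ell\colon E\to[0,\infty)$ for which there is $K\ge2$ such that, for all $x,y,z$ in the same class,
\begin{enumerate}
\item $c(x,z)=c(x,y)c(y,z)$ and $\ell(x,x)=0$;
\item $c(x,y)\,\ell(y,x)\le K\ell(x,y)$;
\item $\ell(x,z)\le K\max\{\ell(x,y),\,c(x,y)\,\ell(y,z)\}$.
\end{enumerate}
The \textbf{growth function} of the gauge at $o\in Z$ is
\[
W_o(R)=\sum_{z\in[o],\ \ell(o,z)\le R}c(o,z)^2 .
\]
\end{definition}

A base point $o$ determines a distance function and a measure on its class, namely
\[
d_o(y,z)=c(o,y)\,\ell(y,z)\qquad\text{and}\qquad m_o(A)=\sum_{z\in A}c(o,z)^2 .
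\]
Conditions (2) and (3) say that
\begin{equation}\label{eq:quasi}
d_o(z,y)\le Kd_o(y,z)\qquad\text{and}\qquad d_o(x,z)\le K\max\{d_o(x,y),d_o(y,z)\}.
\end{equation}
With $B_o(y,R)=\{z\in[o]\mid d_o(y,z)\le R\}$, we have $W_o(R)=m_o(B_o(o,R))\ge1$.

\begin{theorem}\label{thm:criterion}
Suppose that $E$ has a gauge such that, for every $o\in Z$, the function $W_o$ takes finite values and
\[
\liminf_{R\to\infty}\frac{\log W_o(R)}{\log R}<\infty .
\]
Then $E$ is hyperfinite.
\end{theorem}

We fix such a gauge. The plan is to associate with each point a sequence of larger and larger balls, taken from a Borel net, and to show that each class gives rise to only finitely many tails of such sequences.

\begin{definition}
A \textbf{node} is a pair $v=(y,k)\in Z\times\ZZ$. Its \textbf{ball} and its \textbf{density} are
\[
B(v)=\{z\in[y]\mid\ell(y,z)\le2^k\}\qquad\text{and}\qquad V(v)=4^{-k}W_y(2^k)\in(0,\infty).
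\]
Its \textbf{radius} with respect to $o\in[y]$ is $\rho_o(v)=2^kc(o,y)$. Thus
\begin{equation}\label{eq:density}
B(v)=B_o(y,\rho_o(v))\qquad\text{and}\qquad V(v)=m_o(B(v))/\rho_o(v)^2 .
\end{equation}
Two distinct nodes $v,v'$ are \textbf{adjacent} if their balls meet, the ratio of their radii lies in $[1/2,2]$, and $\lfloor\log_2V(v)\rfloor=\lfloor\log_2V(v')\rfloor$.
\end{definition}

The ratio of two radii does not depend on $o$, so adjacency is a locally countable Borel graph on $Z\times\ZZ$. If $v=(y,k)$ and $v'=(y',k')$ are equal or adjacent, then \eqref{eq:quasi}, applied through a common point of their balls, gives
\begin{equation}\label{eq:adjacent}
d_o(y,y')\le2K^2\min\{\rho_o(v),\rho_o(v')\}.
\end{equation}

\begin{claim}\label{claim:net}
There is a Borel set $N$ of pairwise non-adjacent nodes such that every node is equal or adjacent to an element of $N$.
\end{claim}
\begin{proof}
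Fix $k$. If $(y',k)$ is adjacent to $(y,k)$, then $c(y,y')\ge1/2$, and $\ell(y,y')\le2^{k+1}K^2$ by \eqref{eq:adjacent}. Since $W_y$ takes finite values, there are only finitely many such $y'$. So the graph induced on $Z\times\{k\}$ is locally finite, and has a countable Borel colouring. Using disjoint sets of colours for different $k$, we colour the whole graph, and Lemma~\ref{lem:dst}(3) provides $N$.
\end{proof}

Fix an integer $L$ with $2^L\ge2K^6$. Choose a Borel map $f\colon Z\times\ZZ\to N$ such that $f(y,k)$ is equal or adjacent to $(y,k+L)$. It preserves the $E$-class of the first coordinate, so it is countable-to-one. Define a subrelation $F$ of $E$ by
\[
x\mathrel{F}x'\iff\exists m,n\ \ f^m(x,0)=f^n(x',0).
\]
By Lemma~\ref{lem:dst}(1), $F$ is hyperfinite.

\begin{lemma}\label{lem:chain}
Let $x\in[o]$, and write $v_n=f^n(x,0)$ and $\rho_n=\rho_o(v_n)$. Then $2^{L-1}\le\rho_{n+1}/\rho_n\le2^{L+1}$ for all $n$. Moreover, for all sufficiently large $n$,
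\[
B(v_n)\subseteq B_o(o,2K^5\rho_n)\qquad\text{and}\qquad m_o(B(v_n))\ge\tfrac18\,W_o\big(\rho_n/(2K)\big).
\]
\end{lemma}
\begin{proof}
Write $v_n=(y_n,k_n)$. For $n\ge1$, let $\hat v_n=(y_{n-1},k_{n-1}+L)$ and $\hat\rho_n=\rho_o(\hat v_n)=2^L\rho_{n-1}$. The nodes $v_n$ and $\hat v_n$ are equal or adjacent. This gives the first assertion, and also $d_o(y_{n-1},y_n)\le2K^2\rho_n$.

Since $K\rho_{n-1}\le\rho_n$, induction using \eqref{eq:quasi} yields $d_o(x,y_n)\le2K^3\rho_n$. As $\rho_n\to\infty$, it follows that $d_o(o,y_n)\le2K^4\rho_n$ for large $n$. This implies the stated inclusion.

For large $n$ we also have $d_o(y_{n-1},o)\le2K^5\rho_{n-1}\le\hat\rho_n/K$. Hence
\[
B(\hat v_n)\supseteq B_o(o,\hat\rho_n/K)\supseteq B_o\big(o,\rho_n/(2K)\big).
\]
Finally, $V(v_n)\ge V(\hat v_n)/2$ and $\rho_n\ge\hat\rho_n/2$. By \eqref{eq:density}, $m_o(B(v_n))\ge m_o(B(\hat v_n))/8$.
\end{proof}

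\begin{lemma}\label{lem:index}
Each $E$-class contains only finitely many $F$-classes.
\end{lemma}
\begin{proof}
Fix $o\in Z$ and put $A=2^{L+2}K^5$. There is a number $Q$ such that
\begin{equation}\label{eq:doubling}
W_o(AR)\le Q\,W_o(R/A)
\end{equation}
for arbitrarily large $R$. Otherwise $W_o(AR)/W_o(R/A)\to\infty$, which forces $\log W_o(R)/\log R\to\infty$.

Let $x_1,\dots,x_q\in[o]$ be pairwise $F$-inequivalent, and take a large $R$ satisfying \eqref{eq:doubling}. Let $u_i$ be the first node of radius at least $R$ in the sequence $(f^n(x_i,0))_n$. Then $u_1,\dots,u_q$ are distinct elements of $N$. Writing $w=W_o(R/A)$, Lemma~\ref{lem:chain} gives
\[
R\le\rho_o(u_i)<2^{L+1}R,\qquad B(u_i)\subseteq B_o(o,AR),\qquad w/8\le m_o(B(u_i))\le Qw .
\]
By \eqref{eq:density}, any two of the densities $V(u_i)$ have ratio at most $8Q\cdot4^{L+1}$. So $\lfloor\log_2V(u_i)\rfloor$ takes at most $\log_2Q+2L+7$ values, while $\lfloor\log_2(\rho_o(u_i)/R)\rfloor$ takes at most $L+1$ values.

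Consider those $u_i$ for which both integers take prescribed values. As they are not adjacent, their balls are pairwise disjoint. Each ball has mass at least $w/8$, and all of them lie in a set of mass at most $Qw$. There are therefore at most $8Q$ of them. We conclude that
\[
q\le8Q(L+1)(\log_2Q+2L+7),
\]
and this bound does not depend on the points $x_i$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:criterion}.}
The relation $F$ is hyperfinite, so Lemmas~\ref{lem:index} and~\ref{lem:dst}(2) show that $E$ is hyperfinite.\qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:B}.}
Let $c=1$ and let $\ell$ be the path metric of $\Gamma$. This is a gauge with $K=2$, and $W_x(R)=|B_\Gamma(x,R)|$. Theorem~\ref{thm:criterion} applies.\qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:A}.}
The orientation-preserving elements form a subgroup of index at most $2$, so by Lemma~\ref{lem:dst}(2) we may assume that $G$ preserves orientation. Let $Z\subseteq\TT$ be the set of points with trivial stabiliser. Its complement is invariant and countable. It therefore suffices to treat the orbit equivalence relation $E$ on $Z$.

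For $x\in Z$ and $g\in G$, set
\[
c(x,gx)=g'(x)\qquad\text{and}\qquad\ell(x,gx)=1/r(g,x).
\]
These functions are well defined because the action on $Z$ is free. They are Borel, since each $r(g,\cdot)$ is $1$-Lipschitz or identically infinite. Condition (1) of Definition~\ref{def:gauge} is clear. By \eqref{eq:quarter} and \eqref{eq:growth},
\[
r(g^{-1},gx)\ge\frac{g'(x)\,r(g,x)}4\qquad\text{and}\qquad r(hg,x)\ge\min\Big\{\frac{r(g,x)}2,\ \frac{r(h,gx)}{4g'(x)}\Big\}.
\]
These inequalities give conditions (2) and (3) with $K=4$.

Fix $x\in Z$. The quantity $W_x(1/s)$ is the sum estimated in Proposition~\ref{prop:volume}. By Lemma~\ref{lem:basic}(2), it is finite for every $s\le1/2$, and so $W_x$ takes finite values. By Theorem~\ref{thm:thick}, there is $\eta>0$ such that $T(x,s/2,\eta)=\{1\}$ for arbitrarily small $s$. Hence $W_x(R)\le C_\eta R^2$ for arbitrarily large $R$. Theorem~\ref{thm:criterion} now shows that $E$ is hyperfinite.\qed

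\end{document}
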